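\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title[Positive Ricci curvature on contractible manifolds]{Positive Ricci curvature on contractible manifolds that are not Euclidean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
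In every dimension $n\ge5$ there is a complete contractible manifold of positive Ricci curvature which is not homeomorphic to $\R^n$. Our examples have Euclidean volume growth. Each is the interior of a compact contractible manifold with positive Ricci curvature and strictly convex boundary, and that boundary is a homology sphere with binary icosahedral fundamental group. We start from the $E_8$ gravitational instanton and remove its homology by forming the mapping torus of a Coxeter isometry. The geometric step is a theorem which attaches a two-handle along the circle of a mapping torus and produces positive Ricci curvature, a convex boundary and a Ricci-positive boundary metric. Repeating this step gives all higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

We show that a complete contractible manifold of positive Ricci curvature need not be homeomorphic to Euclidean space. There are counterexamples in every dimension $n\ge5$, and they have Euclidean volume growth.

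Recent preprints put metrics of positive sectional curvature on all homotopy spheres of dimension $7$ \cite{HLY} and of dimension $13$ \cite{CDN}. Thus positive curvature does not force a homotopy sphere to be standard. The companion question for open manifolds is whether it forces a contractible manifold to be standard. For sectional curvature it does, by Gromoll and Meyer \cite{GM}. For Ricci curvature it does in dimension three \cite{SY}, and when the volume growth is close to that of $\R^n$ \cite{CC}. To our knowledge the general Ricci question has remained open; see \cite{Sw} for recent work on the topology of contractible manifolds under curvature conditions. We answer it in dimensions at least five. We do not decide which homotopy spheres have positive sectional curvature, and our method does not reach dimension four.

Section~\ref{sec:construction} defines a compact $n$-manifold $\NN^n$ for each $n\ge5$. We state its geometry and its topology separately.

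\begin{thmA}
The manifold $\NN^n$ has a metric of positive Ricci curvature whose boundary is strictly convex and itself has positive Ricci curvature. The interior of $\NN^n$ has a complete metric of positive Ricci curvature and Euclidean volume growth.
\end{thmA}

\begin{thmB}
The manifold $\NN^n$ is contractible, and $\pi_1(\partial\NN^n)$ is the binary icosahedral group of order $120$.
\end{thmB}

\begin{corC}
Let $n\ge5$.
\begin{enumerate}
\item There is a complete contractible $n$-manifold with positive Ricci curvature and Euclidean volume growth which is not homeomorphic to $\R^n$.
\item There is a compact contractible $n$-manifold with positive Ricci curvature and strictly convex boundary which is not homeomorphic to a disk.
\item The standard sphere $S^n$ has a metric of positive Ricci curvature with an isometric reflection whose mirror is not simply connected.
\end{enumerate}
\end{corC}

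\begin{proof}
The fundamental group at infinity of the interior of $\NN^n$ is $\pi_1(\partial\NN^n)\ne1$. This gives (1) and (2). For (3), double $\NN^n$ by the equivariant form of Lemma~\ref{lem:glue}. The double is simply connected and bounds the contractible manifold $\NN^n\times[0,1]$, so it is $S^n$ by the $h$-cobordism theorem.
\end{proof}

\subsection*{The model and its topology}
The $E_8$ gravitational instanton is simply connected, and its end is a cone over the Poincar\'e sphere. Its second homology has rank eight. We use an isometry which acts on this group as a Coxeter element. The associated mapping torus has the homology of a circle, as does the total space of the Milnor fibration of $x^2+y^3+z^5$ \cite{Mi}. A two-handle along the circle makes it contractible and leaves the icosahedral group in the boundary.

\subsection*{The metric construction and its relation to earlier work}
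The starting point is the strategy of \cite{HLY,CDN}: a varying fibre radius pays for a twist, and pieces are joined along boundaries whose second fundamental forms have positive sum. No theorem from those papers is used.

Our fibre is a circle, and it must be long where the twist takes place and short where the handle is attached. We therefore build the handle first, over a cone, and insert the mapping torus last, at a much smaller scale. The handle is made by collapsing the circle around a ray. The main difficulty is the endpoint of the ray. There we obtain a boundary component of very small volume, and the small volume allows us to fill it.

Several ingredients are known. The gluing lemma is Perelman's \cite{Pe}, the neck lemma is a version of one of Colding and Naber \cite{CN}, and the replacement lemma is a case of Gromov's local flexibility \cite{BH}. The profile which collapses a circle around a point is essentially that of Sha and Yang \cite{ShY}. Positive Ricci curvature on the closed manifolds $\partial\NN^n$ follows from \cite{Re}. A circle whose length decreases outwards was used by Nabonnand \cite{Na}, and the conformal perturbations are in the manner of Ehrlich \cite{Eh}. The new points are the handle theorem, Theorem~\ref{thm:handle}, and its application to the Coxeter mapping torus.

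Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:construction} defines $\NN^n$, Section~\ref{sec:topology} proves Theorem~B, and Section~\ref{sec:geometry} proves Theorem~A.

\section{Preliminaries}\label{sec:prelim}

\subsection{Curvature and boundary conventions}
Principal curvatures of a boundary are taken for the outward normal, so they are positive for a small ball. For a metric $G=N^2d\theta^2+g_\theta$, put $\nu=N^{-1}\partial_\theta$, $K=\frac1{2N}g_\theta^{-1}\partial_\theta g_\theta$ and $\dot K=N^{-1}\partial_\theta K$. The Gauss, Codazzi and Riccati equations give
\begin{equation}\label{eq:slice}
\begin{aligned}
\Ric_G(\nu,\nu)&=-N^{-1}\Delta N-\tr\dot K-|K|^2,\\
\Ric_G(\nu,\cdot)&=\dv K-d\tr K,\\
\Ric_G|_{\rm slice}&=\Ric_{g_\theta}-N^{-1}\Hess N-\dot K-(\tr K)K .
\end{aligned}
\end{equation}

\begin{definition}
A compact connected Riemannian manifold is \emph{admissible} if it has positive Ricci curvature and its boundary is connected, strictly convex and of positive Ricci curvature.
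\end{definition}

A totally geodesic boundary can replace a strictly convex one here. Indeed, multiply the metric by $e^{2\epsilon u}$, where $u$ vanishes on the boundary and has outward derivative one, and take $\epsilon>0$ small.

\subsection{Gluing, replacement and necks}

\begin{lemma}[Perelman \cite{Pe}; see also \cite{BWW}]\label{lem:glue}
Suppose two manifolds of positive Ricci curvature have isometric compact boundary components whose second fundamental forms have positive definite sum. Then their union has a smooth metric of positive Ricci curvature which is unchanged outside a prescribed neighbourhood of the seam.
\end{lemma}

The proof interpolates in the normal coordinate and ends with a $C^2$-small approximation, which may be averaged. It therefore preserves a compact group of symmetries.

\begin{lemma}\label{lem:replace}
Let $g$ and $g'$ be metrics of positive Ricci curvature near a closed submanifold, with the same $1$-jet along it, and let $r$ be the $g$-distance from it. There is a cutoff $\chi(r)$, equal to one near $0$ and with arbitrarily small support, such that $g+\chi(g'-g)$ has positive Ricci curvature.
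\end{lemma}

\begin{proof}
A logarithmic cutoff can be supported in $[0,\epsilon)$ and satisfy $|r\chi'|+|r^2\chi''|\le\epsilon$. Since $g'-g=O(r^2)$, the terms containing derivatives of $\chi$ are $O(\epsilon)$. The Ricci tensor is affine in second derivatives, so it equals $(1-\chi)\Ric_g+\chi\Ric_{g'}+O(\epsilon)$.
\end{proof}

\begin{lemma}\label{lem:neck}
Let $W$ be compact with positive Ricci curvature. Suppose its boundary $(L^l,h_0)$ is connected and has principal curvatures at least $\mu_0>0$. Let $h_s$, $0\le s\le1$, be a smooth path of metrics of constant volume with $\Ric_{h_s}>(l-1)\mu_0^2h_s$. For every $\mu_1\in(0,\mu_0)$, the manifold $W$ has a metric of positive Ricci curvature which is $dt^2+a(t)^2h_1$ in a collar, with
\[
a=1,\qquad \mu_1<a'<\mu_0,\qquad a''<0
\]
at the boundary. A compact group preserving the data preserves this metric and acts on the collar through $L$.
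\end{lemma}

\begin{proof}
By Moser's argument we may assume that all $h_s$ have the same volume form. This step is equivariant if the gradient of a solution of Poisson's equation is used. We may also assume that the path is constant near its ends. Put $\delta=(\mu_0-\mu_1)/2$. On $[1,e^T]\times L$ consider
\[
dt^2+a(t)^2h_{(\log t)/T},\qquad a(t)=t\bigl(\mu_0-\delta T^{-1}\log t\bigr).
\]
For $T>1$ we have $\mu_1<a'<\mu_0$ and $a''=-\delta/(Tt)$. In \eqref{eq:slice}, $K=a'/a+K_0$, where $K_0$ is trace-free, $K_0=O(T^{-1}t^{-1})$ and $\dot K_0=O(T^{-1}t^{-2})$. The radial Ricci curvature is
\[
-la''/a-|K_0|^2\ge cT^{-1}t^{-2}-O(T^{-2}t^{-2}).
\]
The mixed term is $O(T^{-1}t^{-2})$, and the tangential block is at least $ct^{-2}-O(T^{-1}t^{-2})$. Hence the Ricci tensor is positive for large $T$.

The inner boundary has metric $\mu_0^2h_0$ and principal curvatures greater than $-1$. Scale lengths in $W$ by $\mu_0$, apply Lemma~\ref{lem:glue}, and rescale the result.
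\end{proof}

Any path of Ricci-positive metrics satisfies the hypothesis after its volume is normalised and $\mu_0$ is decreased.

\subsection{The $E_8$ instanton}
Let $\Gamma\subset\mathrm{SU}(2)$ be the binary icosahedral group and let $E$ be the smooth manifold underlying the minimal resolution of $\mathbb C^2/\Gamma$. It retracts onto a tree of eight spheres of self-intersection $-2$. Thus it is simply connected and its only reduced homology is $H_2(E)\cong\Z^8$. We use two theorems of Kronheimer.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{K1}, \cite{K2}}]\label{thm:kron}
Suppose three classes in $H^2(E;\R)$ do not vanish simultaneously on any integral class of square $-2$. Then they are the K\"ahler classes of an ALE hyperk\"ahler structure on $E$. Two ALE hyperk\"ahler four-manifolds are isomorphic if some diffeomorphism identifies their triples of K\"ahler classes.
\end{theorem}

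These metrics are Ricci-flat. They are asymptotic to the flat cone $\R^4/\Gamma$, with error $O(r^{-4})$ and the corresponding decay of derivatives.

\section{The construction}\label{sec:constru\label{sec:construction}ction}

\begin{definition}
An \emph{admissible pair} $(F,\varphi)$ consists of an admissible manifold $(F,g)$ and a diffeomorphism $\varphi$ of $F$ which is the identity near $\partial F$. We require a smooth path $g_\theta$ of metrics of positive Ricci curvature from $g$ to $\varphi^*g$, all equal to $g$ near $\partial F$.
\end{definition}

Let $d=\dim\partial F$. The mapping torus $T_\varphi$ has boundary $\partial F\times S^1$. Choose a disk $D^d\subset\partial F$ and attach a two-handle:
\[
\NN(F,\varphi)=T_\varphi\cup_{D^d\times S^1}D^d\times D^2 .
\]

\begin{proposition}\label{prop:pair}
There is an admissible pair $(F,\varphi)$ such that $F$ is a compact four-dimensional deformation retract of $E$, the boundary $\partial F$ is the Poincar\'e sphere $P=S^3/\Gamma$, and $1-\varphi_*$ is an automorphism of $H_2(F;\Z)$.
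\end{proposition}

\begin{proof}
\emph{The isometry.} The Picard--Lefschetz twist in each of the eight spheres induces the corresponding reflection of $H^2(E)$. Their product induces a Coxeter element, whose characteristic polynomial is the cyclotomic polynomial $C_{30}$. Let $\xi\in H^2(E;\mathbb C)$ be an eigenvector with eigenvalue $\zeta=e^{2\pi i/30}$. Its annihilator in $H_2(E;\mathbb Q)$ is a proper invariant subspace, and is zero because $C_{30}$ is irreducible.

Theorem~\ref{thm:kron} therefore gives an ALE hyperk\"ahler structure with $[\omega_1]=0$ and $[\omega_2+i\omega_3]=\xi$. Multiplying $\omega_2+i\omega_3$ by $\zeta$ gives a second structure with the same metric, and the product of twists identifies their K\"ahler classes. Hence there is an isometry $\psi$ with $\psi^*\xi=\zeta\xi$. As $\psi^*$ is an integral matrix of size eight, its characteristic polynomial is $C_{30}$. In particular
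\begin{equation}\label{eq:det}
\det(1-\psi^*)=C_{30}(1)=1 .
\end{equation}

\emph{An invariant convex domain.} The isometry group is compact, since the curvature is nonzero and decays at infinity. Extend the function $r^2$ smoothly from the end and average it over this group. The average has Hessian $2g+o(1)$ and is asymptotic to the squared distance from a point. A large sublevel set $F$ is therefore an invariant deformation retract of $E$ with strictly convex boundary. The Gauss equation shows that $\partial F$ has positive sectional curvature. The complement of $F$ is a product, so $\pi_1(\partial F)\cong\Gamma$.

Since $F$ has boundary, it has a function $w$ without critical points. For $u=-e^{Cw}$ and large $C$, the first variation $-2\Hess u-(\Delta u)g$ of the Ricci tensor of $e^{2\epsilon u}g$ is positive definite. This remains true when $u$ is averaged. For small $\epsilon>0$ we obtain an invariant admissible metric on $F$.

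\emph{Untwisting the boundary.} Normalised Ricci flow joins the boundary metric to a round one through $\psi$-invariant metrics of positive Ricci curvature \cite{Ha}. The limit is the Poincar\'e sphere. By Lemma~\ref{lem:neck}, we may assume that $F$ has a collar $dt^2+a(t)^2g_P$ on which $\psi$ acts by an isometry of $P$. The isometry group of $P$ is $\mathrm{SO}(3)$, so there is a path $R_s$ of isometries from the identity to $\psi|_P$.

Let $\beta(t)$ be a cutoff in the collar which equals one near the boundary. Put $\Psi_s(t,x)=(t,R_{s\beta(t)}^{-1}x)$, and extend $\Psi_s$ by the identity. Then $\varphi=\psi\circ\Psi_1$ is the identity near $\partial F$. The metrics $\Psi_s^*g$ equal $g$ there and join $g$ to $\varphi^*g$. Since $\varphi$ is homotopic to $\psi$, the last assertion follows from \eqref{eq:det}.
\end{proof}

With this pair, define
\[
\NN^5=\NN(F,\varphi),\qquad \NN^{n+1}=\NN(\NN^n,\mathrm{id})\quad(n\ge5).
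\]

\section{The topological type}\label{sec:topology}

\begin{proof}[Proof of Theorem B]
Suppose that $F$ is simply connected and that $1-\varphi_*$ is invertible on $\widetilde H_*(F;\Z)$. By the Wang sequence, the projection $T_\varphi\to S^1$ is a homology isomorphism. It is also an isomorphism on fundamental groups. The two-handle is attached along a section, so $\NN(F,\varphi)$ is simply connected and acyclic, hence contractible. This applies to the pair in Proposition~\ref{prop:pair}, and then inductively to $(\NN^n,\mathrm{id})$.

The boundary of $\NN(F,\varphi)$ is
\[
\bigl((\partial F\setminus\operatorname{int}D^d)\times S^1\bigr)\cup\bigl(S^{d-1}\times D^2\bigr).
\]
For $d\ge3$, van Kampen's theorem identifies its fundamental group with $\pi_1(\partial F)$. Thus $\pi_1(\partial\NN^n)\cong\Gamma$ for all $n\ge5$.
\end{proof}

\section{The metric of positive Ricci curvature}\label{sec:geometry}

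Theorem~A will follow from a statement about arbitrary admissible pairs.

\begin{theorem}\label{thm:handle}
If $(F,\varphi)$ is an admissible pair and $\dim F\ge4$, then $\NN(F,\varphi)$ has an admissible metric.
\end{theorem}

After two preparatory subsections, the proof has four steps. Over a cone on $\partial F$ we first collapse the circle around one point. We then collapse it around a ray from that point to the boundary. Next we fill the junction of the two. Finally we replace the vertex of the cone by $T_\varphi$.

\subsection{Circle models}
Let $X$ be a manifold with corners, and let $Z$, the \emph{axis}, be a union of disjoint compact boundary faces. Let $\widehat X$ be $X\times S^1$ with the circles over $Z$ collapsed. A \emph{circle model} is a metric $g$ on $X$ and a function $N\ge0$, vanishing exactly on $Z$, with the following property. For each component $Z_i$ there is a constant $c_i>0$ such that $g+c_i^{-2}N^2d\theta^2$ is smooth on $\widehat X$ near $Z_i$.

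The Ricci tensor of the model is that of $g+N^2d\theta^2$. Its two blocks are
\[
\Ric_g-N^{-1}\Hess N,\qquad -N^{-1}\Delta N .
\]
They extend continuously to the axis and do not change when $N$ is multiplied by a constant. The model is \emph{positive} if both are positive. The next lemma removes all the cone angles at once and makes the circle short.

\begin{lemma}\label{lem:axis}
Suppose a circle model has $\Ric\ge b$ and that $N^{-1}\Hess N$ is bounded. Let $k>0$ be a smooth function which equals $c_i$ near $Z_i$ and is locally constant outside a compact subset of $X\setminus Z$. Put
\[
N_\tau=N\bigl(\tau N^2+k^{2/\eta}\bigr)^{-\eta/2}.
\]
Let $b'<b$. For every sufficiently small $\eta>0$, and then all sufficiently large $\tau$, the metric $g+N_\tau^2d\theta^2$ is smooth on $\widehat X$ and has $\Ric>b'$. The choices are uniform in compact smooth families.
\end{lemma}

\begin{proof}
Near $Z_i$, the ratio of $N_\tau$ to $N/c_i$ is a smooth function of $N^2$ which equals one on the axis. This gives smoothness. Where $k$ is constant, write $N_\tau=\Psi(N)$ and $y=\tau x^2/(\tau x^2+k^{2/\eta})\in[0,1)$. Then
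\[
\vartheta:=\frac{x\Psi'}{\Psi}=1-\eta y,\qquad
\frac{x^2\Psi''}{\Psi}=-2\eta y(1-y)-\eta y\vartheta\le0 .
\]
Therefore $-N_\tau^{-1}\Hess N_\tau\ge-\vartheta N^{-1}\Hess N$, and both Ricci blocks decrease by at most $C\eta$. On the remaining compact set, $\tau^{\eta/2}N_\tau$ converges smoothly to $N^{1-\eta}$. The same estimate holds for this limit.
\end{proof}

\subsection{Collapsing the circle around a point}
Let $j\ge2$, and let $A,B,U$ be functions of $\rho$. The metric
\begin{equation}\label{eq:ansatz}
\frac{d\rho^2}{AU}+\rho^2g_{S^j}+BU\,d\theta^2
\end{equation}
is doubly warped. Put $S=\frac12\sqrt{A/B}\,\bigl(\sqrt{A/B}\,(BU)'\bigr)'$, which is minus the curvature of the $(\rho,\theta)$-plane. The Ricci eigenvalues in the radial, circle and sphere directions are
\begin{equation}\label{eq:eigen}
\begin{gathered}
-\frac{j(AU)'}{2\rho}-S,\qquad -\frac{jA(BU)'}{2\rho B}-S,\\
\frac{(j-1)(1-AU)}{\rho^2}-\frac{(AU)'}{2\rho}-\frac{A(BU)'}{2\rho B}.
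\end{gathered}
\end{equation}
All three are affine in $U$. Given $\lambda\in(0,1)$ and $m>0$, set
\[
\alpha=j-1+\tfrac12(1-\lambda^2),\qquad v=(m/\rho)^\alpha .
\]

\begin{lemma}\label{lem:hole}
Let $A=\lambda^2(1-\rho^2)$ and $B=1-\kappa(\rho^2-b)$, where $0\le\kappa\le1$ and $0\le b\le m^2$. Compare the eigenvalues \eqref{eq:eigen} with $\lambda^2$ times their values for $\lambda=1$ and $U=1$.
\begin{enumerate}
\item For $U=1$ they are at least as large.
\item There are $\rho_1,c>0$, depending only on $j$ and $\lambda$, such that for $U=1-v$ and $m\le\rho\le\rho_1$ they are larger by at least $cv/\rho^2$. If $\kappa=0$, then also $S<0$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Introducing $\lambda$ multiplies each eigenvalue by $\lambda^2$ and adds $(j-1)(1-\lambda^2)/\rho^2$ to the sphere eigenvalue. This proves (1).

We have $A',B'=O(\rho)$ and $B''=O(1)$. Replacing $U=1$ by $1-v$ therefore adds
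\[
\tfrac A2\bigl(v''+jv'/\rho\bigr)+O(v)=\tfrac A4\alpha(1-\lambda^2)\,v/\rho^2+O(v)
\]
to the radial and circle eigenvalues. To the sphere eigenvalue it adds
\[
A\bigl((j-1)v/\rho^2+v'/\rho\bigr)+O(v)=-\tfrac A2(1-\lambda^2)\,v/\rho^2+O(v).
\]
As $A,v\le1$, this loss is at most half the gain from $\lambda$, up to $O(v)$. Finally, $S=-Av''/2+O(v)$ when $\kappa=0$.
\end{proof}

We now describe the resulting global operation. Let $Y^{j+1}$ be closed and connected, with positive Ricci curvature and constant curvature one near a point $p$. Near $p$ its metric is $d\rho^2/A+\rho^2g_{S^j}$ with $A=1-\rho^2$. Let $\chi(\rho)$ be a cutoff equal to one near $p$. Multiply $A$ by $1-(1-\lambda^2)\chi$. For $\lambda$ close to one the Ricci curvature stays positive, by Lemma~\ref{lem:hole}(1) near $p$ and by continuity elsewhere.

A \emph{potential} is a function $\Phi$ on $Y\setminus\{p\}$ with $\Delta\Phi>0$ and $\Phi=\rho^{-\alpha}$ near $p$. To construct one, let $\Phi_1$ be radial and supported where $\chi=1$, with
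\[
\Phi_1'=-\alpha\beta(\rho)\rho^{-\alpha-1},
\]
where $\beta$ is a nonincreasing cutoff equal to one near $0$. Since $\alpha+1>j$, the function $\Phi_1$ is subharmonic and convex along radial geodesics. Both properties hold with a positive lower bound on a small punctured ball $D$ about $p$. Choose a smooth function $w$ which is constant near $p$ and has all its critical points in $D$. This is possible because a diffeomorphism moves any finite set into $D$. For large $C$, we have $\Delta e^{Cw}>0$ outside $D$. For small $\epsilon>0$ and a suitable constant, we may then take
\begin{equation}\label{eq:potential}
\Phi=\Phi_1+\epsilon e^{Cw}+\mathrm{const}.
\end{equation}

\begin{lemma}\label{lem:drill}
Remove $\{\rho<m\}$ from $Y$, multiply $A$ by $1-\chi v$, and put $N^2=1-m^\alpha\Phi$. For small $m$ this is a positive circle model with axis $\{\rho=m\}$.
\end{lemma}

\begin{proof}
On a fixed small ball this is \eqref{eq:ansatz} with $B=1$ and $U=1-v$. The function $U$ has a simple zero at $\rho=m$, so we have a circle model, and it is positive there by Lemma~\ref{lem:hole}. Outside that ball, the base block changes by $O(m^\alpha)$ and
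\[
-N^{-1}\Delta N=\tfrac12m^\alpha\Delta\Phi+O(m^{2\alpha})>0 .\qedhere
\]
\end{proof}

\subsection{The first hole}
Let $(F,\varphi)$ be as in Theorem~\ref{thm:handle}. Write $(H,h)$ for $\partial F$ and $d=\dim H\ge3$. Choose $\mu>0$ smaller than the principal curvatures of $\partial F$ and such that $\Ric_h>(d-1)\mu^2h$. The cone
\[
Y=(0,\pi/2]\times H,\qquad dz^2+\mu^2\sin^2\!z\;h,
\]
has $\Ric\ge d$. We call $z=0$ the \emph{vertex} and $z=\pi/2$ the \emph{equator}. Every construction below extends evenly across the equator, which therefore stays totally geodesic.

Fix $p\in H$. Let $x_0=(\pi/4,p)$ and let $\gamma$ be the geodesic $[\pi/4,\pi/2]\times\{p\}$. Use Lemma~\ref{lem:replace} in normal coordinates to give $Y$ constant curvature one near $x_0$. By the Gauss lemma, $\gamma$ remains a radial geodesic.

We carry out the construction of Lemma~\ref{lem:drill} at $x_0$, with $j=d$ and a special choice of $w$. Let $w=z^2$ near the vertex. Let $w=(\pi/2-z)^2$ near the equator and near $\gamma\setminus D$. Near the rest of $\gamma$, let $w$ be a function of $z$ which is constant near $x_0$. The complement of suitable such neighbourhoods is connected and meets $D$, so all other critical points can be moved into $D$.

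At the vertex and on the equator we have $\Delta w>0$. Thus \eqref{eq:potential} still has $\Delta\Phi$ bounded below by a positive constant. Along $\gamma$, its gradient is tangent to $\gamma$. Its second derivative along $\gamma$ is positive for large $C$ and small $\epsilon$. The proof of Lemma~\ref{lem:drill} applies, uniformly up to the vertex.

The resulting model has a connected axis. Multiply $N$ by a constant so that it defines a smooth metric $G_0$ on
\[
M_0=\bigl((Y\setminus\operatorname{int}D^{d+1})\times S^1\bigr)\cup\bigl(S^d\times D^2\bigr).
\]
The circles over the remaining part of $\gamma$ form a disk $\Sigma\subset M_0$, with metric $dt^2+f(t)^2d\theta^2$ for $0\le t\le\ell$. For a sufficiently small hole we have the following properties.
\begin{enumerate}
\item[(a)] $G_0$ has positive Ricci curvature. Near the vertex, $N$ is a smooth positive function of $z^2$.
\item[(b)] On the equator, $N$ is constant and the base metric is $\mu^2h$.
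\item[(c)] $\Sigma$ is totally geodesic and has a parallel normal frame which is invariant under the circle.
\item[(d)] $f'(0)=1$, $f'(\ell)=0$ and $f''/f<0$ on $[0,\ell]$.
\end{enumerate}
Property (c) holds because $\gamma$ is a geodesic and $\nabla N$ is tangent to it. In (d), the inequality follows from $S<0$ near the hole and from the convexity of $\Phi$ along the rest of $\gamma$. In particular $0\le f'<1$ for $t>0$.

\subsection{Collapsing the circle around the ray}
We first put $G_0$ into a standard form near $\Sigma$. Choose an interval ending at $\ell$ on which $df'^2+ff''<0$. Let $\kappa:[0,\ell]\to[0,1]$ be smooth, equal to one outside this interval and to zero near $\ell$. Consider
\begin{equation}\label{eq:tube}
G=dt^2+f(t)^2h_t,\qquad
h_t=\frac{d\rho^2}{1-\rho^2}+\rho^2g_{S^{d-1}}+\bigl(1-\kappa(t)\rho^2\bigr)d\theta^2 .
\end{equation}
For small $t$, the metric $h_t$ is the unit round metric on $S^{d+1}$. Hence $G$ is smooth and rotationally symmetric about $t=0$, and has positive curvature there. Along the disk $\{\rho=0\}$, its Ricci eigenvalues are
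\begin{equation}\label{eq:ondisk}
-(d+1)\frac{f''}f,\qquad
\frac{d-1+\kappa-df'^2-ff''}{f^2},\qquad
\frac{d\kappa-df'^2-ff''}{f^2}.
\end{equation}
They are positive by (d) and the choice of $\kappa$.

This disk is totally geodesic, has a parallel normal frame, and is isometric to $\Sigma$. By (c), the normal exponential maps identify the $1$-jets of $G$ and $G_0$. Apply Lemma~\ref{lem:replace} in the double across the equator. We may now assume that $G_0=G$ near $\Sigma$.

This replacement commutes with the rotations and reflections of the circle, so the result is again a circle model. On the equator, $N$ is still constant because $\kappa(\ell)=0$. The two base metrics on the equator have positive Ricci curvature and the same $1$-jet at $p$. We choose the cutoff so that their interpolation has positive Ricci curvature too.

Choose $t_1>0$ so that the ball $\{t\le2t_1\}$ lies in the region where \eqref{eq:tube} holds with $\kappa=1$. Remove $\{t<t_1\}$, and call the new boundary the \emph{inner wall}. Choose $\rho_0$ so that the tube $\{t\ge t_1,\ \rho\le\rho_0\}$ also lies in the region where \eqref{eq:tube} holds. Let $\chi(\rho)$ be supported in $\rho<\rho_0$ and equal to one for $\rho\le\rho_0/2$.

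We use new parameters $\lambda$ and $m$, and take $j=d-1$. In the tube, remove $\{\rho<m\}$ and replace $h_t$ by \eqref{eq:ansatz}, with
\begin{equation}\label{eq:string}
A=\bigl(1-(1-\lambda^2)\chi\bigr)(1-\rho^2),\qquad
B=1-\kappa(t)(\rho^2-m^2\chi),\qquad U=1-\chi v .
\end{equation}
On the new axis $\rho=m$ we have $B=1$. Thus the axis constant $\frac12\sqrt{AB}\,U'$ is independent of $t$, and we have a circle model.

\begin{lemma}\label{lem:string}
Choose $\rho_0$ small, then $\lambda$ close to one, and then $m$ small. The resulting circle model is positive, and $\Ric_{h_{t_1}}>df'(t_1)^2h_{t_1}$. After a further change away from the axis and the inner wall, the model induced on the equator is positive as well.
\end{lemma}

\begin{proof}
The endomorphism $K_0=\frac12h_t^{-1}\partial_th_t$ has one possibly nonzero eigenvalue,
\[
q=-\frac{\kappa'(\rho^2-m^2\chi)}{2B},
\]
in the circle direction. Both $q$ and $\partial_tq$ are $O(\rho^2)$. Up to the factor $-f^{-1}$, the mixed Ricci term in \eqref{eq:slice} is
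\[
\sqrt{AU}\,\Bigl(\partial_\rho q+q\,\partial_\rho\log\sqrt{BU}\Bigr).
\]
Since $\alpha\ge1$, we have $\rho^2-m^2\le2\rho^2(1-v)$. Also $|U'|\le C/\rho$. The mixed term is therefore $O(\rho)$, even at the axis. These bounds are uniform in $\lambda$ and $m$.

Up to errors $O(\rho)$, the Ricci tensor thus consists of the blocks
\[
-(d+1)f''/f,\qquad f^{-2}\bigl(\Ric_{h_t}-df'^2-ff''\bigr).
\]
Let $R_t$ be the diagonal tensor with entry $d\kappa$ in the circle direction and $d-1+\kappa$ in the other directions. By \eqref{eq:ondisk} and compactness, there is $\epsilon>0$ with the following property. If $\rho_0$ is small and $\Ric_{h_t}\ge R_t-\epsilon$, then the tube has positive Ricci curvature. We also require $\epsilon<d(1-f'(t_1)^2)$.

The original $h_t$ has Ricci tensor $R_t$ at $\rho=0$. It therefore satisfies the inequality with $\epsilon/3$ when $\rho_0$ is small. After introducing $\lambda$, the inequality holds with $2\epsilon/3$, by Lemma~\ref{lem:hole}(1) where $\chi=1$ and by continuity elsewhere. After introducing $m$, it holds with $\epsilon$. This follows from Lemma~\ref{lem:hole}(2) on $\rho\le\rho_1$, where we take $\rho_1\le\rho_0/2$, and from $C^2$-convergence on $\rho\ge\rho_1$. At $t=t_1$ we have $R_t=d$, and $h_{t_1}$ is round outside the tube. This proves the first assertions.

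On the equator $B=1$. Up to a constant scale, its base metric is exactly that of Lemma~\ref{lem:drill}, and $N^2=f(\ell)^2U$. Let $\Phi_H$ be a potential for the equator, chosen after $\lambda$ and before $m$. The function $(1-m^\alpha\Phi_H)/U$ equals one on a fixed neighbourhood of the axis and is $1+O(m^\alpha)$ in $C^2$. Extend it evenly off the equator, with the same two properties and equal to one outside a fixed collar. Multiply $N^2$ by this extension. For small $m$ the whole model stays positive, and the equator becomes the positive model of Lemma~\ref{lem:drill}.
\end{proof}

\subsection{Filling the inner wall}
The inner wall is a circle model on $[m,1]\times S^{d-1}$ with an axis at each end. Its total space is $L=S^{d-1}\times S^2$, where $S^2$ is formed from the interval and the circle. We first find its deformation class.

\begin{lemma}\label{lem:link}
For $\lambda$ close to one and $m$ small, the model $h_{t_1}$ is joined by positive circle models, invariant under $\mathrm O(d)$, to a product of a round $S^{d-1}$ with a round $S^2$.
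\end{lemma}

\begin{proof}
In \eqref{eq:string}, with $\kappa=1$, replace $\chi$ by $(1-s)\chi+s$ in $A$ and $U$, and by $(1-s)\chi$ in $B$. For $\rho\le\rho_0/2$, positivity follows from Lemma~\ref{lem:hole} as before. For $\rho\ge\rho_0/2$, the model is $C^2$-close to the round one, up to the axis $\rho=1$.

At $s=1$ we have $A=\lambda^2B$. After rescaling the circle, the model is
\[
\frac{d\rho^2}V+\rho^2g_{S^j}+V\,d\theta^2,\qquad V=\lambda^2(1-\rho^2)(1-v).
\]
By \eqref{eq:eigen}, positivity now means
\begin{equation}\label{eq:V}
(\rho^jV')'<0,\qquad (j-1)(1-V)-\rho V'>0 .
\end{equation}
The first inequality shows that $V$ has one critical point, a nondegenerate maximum. Write $V=V_{\max}-y^2$ for a smooth coordinate $y$, and regard $\rho$ as a function of $y$.

Subtracting a positive constant from $V$ preserves \eqref{eq:V}. We may therefore replace $V$ by $e^2-y^2$, on $|y|\le e$, for any $0<e\le\sqrt{V_{\max}}$. Put $y=e\cos\sigma$ and divide the circle length by $e$. The model becomes
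\[
\rho'(e\cos\sigma)^2d\sigma^2+\rho(e\cos\sigma)^2g_{S^j}+\sin^2\!\sigma\,d\theta^2,\qquad 0\le\sigma\le\pi .
\]
This family extends smoothly to $e=0$. There it is the required product, up to the constant scale of the circle.
\end{proof}

The inner wall has the model $f(t_1)^2h_{t_1}$. By Lemma~\ref{lem:string}, we can choose
\[
\mu_0>\mu_1>f'(t_1)/f(t_1)
\]
so that this model has $\Ric>d\mu_0^2$.

Apply Lemma~\ref{lem:axis} simultaneously to the whole model, its equator, its inner wall, and the family in Lemma~\ref{lem:link}. Choose $k$ to be even across the equator, constant near the vertex, and a function of $\rho$ near the inner wall. On the family, choose it to be $\mathrm O(d)$-invariant and to extend the choice on the wall. Fix one sufficiently small $\eta$.

For all $\tau\ge\tau_0$ we obtain a smooth metric of positive Ricci curvature. Its equator is totally geodesic and has positive Ricci curvature. Its inner wall $L$ carries a metric $e_\tau$ with $\Ric>d\mu_0^2$. The principal curvatures of the wall are $-f'/f$ in the base directions and $-\vartheta f'/f$ in the circle direction, where $0<\vartheta\le1$. They are all greater than $-\mu_1$. Moreover $N_\tau$ decreases to zero as $\tau\to\infty$, so
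\begin{equation}\label{eq:vol}
\operatorname{vol}(L,e_\tau)\ \text{decreases to }0 .
\end{equation}

Lemmas~\ref{lem:link} and~\ref{lem:axis} join $e_{\tau_0}$, through Ricci-positive metrics, to the product of a round $S^{d-1}$ with a positively curved sphere of revolution. Linear interpolation of its concave profile with a sine profile makes the latter round. A product of round spheres bounds an admissible metric on
\[
W=S^{d-1}\times D^3,
\]
obtained by perturbing the product with a hemisphere. Thus a fixed path of Ricci-positive metrics joins $\partial W$ to $e_{\tau_0}$.

Continue this path by $e_{\tau'}$ for $\tau_0\le\tau'\le\tau$. Rescale every metric on it to have volume $\operatorname{vol}(L,e_\tau)$, and rescale $W$ accordingly. By \eqref{eq:vol}, the metrics $e_{\tau'}$ are only shrunk, so they retain $\Ric>d\mu_0^2$. As $\tau\to\infty$, the Ricci curvatures on the fixed path and the principal curvatures of $\partial W$ tend to infinity.

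For large $\tau$, Lemma~\ref{lem:neck} therefore applies with $l=d+1$. It gives a metric of positive Ricci curvature on $W$ whose boundary is $(L,e_\tau)$ and has principal curvatures greater than $\mu_1$. We fix such a $\tau$ and attach $W$ to the inner wall by Lemma~\ref{lem:glue}. Call the result $M_1$.

We record its diffeomorphism type. The modified tube is $S^{d-1}\times[t_1,\ell]\times D^2$. Its union with $W$ is the product of $S^{d-1}$ with a three-ball, and is attached to the rest along the product of $S^{d-1}$ with a boundary disk of that ball. It is therefore a collar, and $M_1$ is diffeomorphic to the complement in $M_0$ of the ball $\{t<t_1\}$ and the tube $\{\rho<\rho_0\}$.

The orbit space of this complement is $Y$ with a neighbourhood of $\gamma$ removed, which is again diffeomorphic to $Y$. The circles are collapsed over one $d$-disk in its boundary. Hence
\begin{equation}\label{eq:type}
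M_1\cong(Y\times S^1)\cup_{D^d\times S^1}D^d\times D^2 .
\end{equation}

\subsection{Inserting the mapping torus and completion of the proof}
Near the vertex, the metric on $M_1$ is
\[
dz^2+\mu^2\sin^2\!z\;h+N(z)^2d\theta^2,
\]
where we now write $N$ for $N_\tau$. This is a smooth positive function of $z^2$, and the Ricci curvature has a positive lower bound. Put $R_0=N(0)$. The circle length is now fixed, and we insert $F$ at a much smaller scale.

Parametrise the path $g_\theta$ by $[0,2\pi]$, making it constant near the ends. It defines a metric on each fibre of $T_\varphi$. Let $u$ be the fibrewise solution of $\Delta_{g_\theta}u=1$ with zero boundary values. By uniqueness, $u$ is a smooth function on $T_\varphi$. For $R\in[R_0/2,2R_0]$, consider
\[
G_\sigma=\sigma^2g_\theta+R^2(1-C\sigma^2u)^2d\theta^2 .
\]
In \eqref{eq:slice}, $K$ and $\dot K$ are bounded as $\sigma\to0$. The Ricci curvature in the circle direction is at least $C-C_0-o(1)$, the mixed term is at most $C_0/\sigma$, and the fibre block is at least $c_0/\sigma^2$. The positive constants $C_0$ and $c_0$ do not depend on $C$, once $\sigma$ is small. Fix $C>C_0+C_0^2/c_0+1$. Then $G_\sigma$ has positive Ricci curvature for all small $\sigma$.

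Its boundary metric is $\sigma^2h+R^2d\theta^2$. The second fundamental form has no mixed term. It exceeds $\mu/\sigma$ along $H$, and is at least $-C_1\sigma$ along the circle, for a constant $C_1$.

We compensate for this last term by increasing the concavity of $N$ at the vertex. Replace $N$ by $Ne^{\omega}$, where
\[
\omega'=-C_2z\chi(z)
\]
and $\omega$ vanishes outside the support of $\chi$. Here $\chi$ is a logarithmic cutoff, equal to one near $0$, supported in $[0,\epsilon)$, and satisfying $C_2|z\chi'|\le\epsilon$. Then $\omega'\le0$ and $\omega''\le\epsilon$, while $\omega$ and $\omega'$ tend to zero with $\epsilon$. The Ricci eigenvalues decrease by at most $o(1)$ as $\epsilon\to0$, so they remain positive. Taking $C_2$ large and then $\epsilon$ small, we arrange that near the vertex
\[
-N'/N>C_1\mu z,\qquad R_0/2<N<2R_0 .
\]

Cut $M_1$ at a small value $z=z_1$, and put $\sigma=\mu\sin z_1$ and $R=N(z_1)$. The new boundary is isometric to the boundary of $(T_\varphi,G_\sigma)$. Its principal curvatures are greater than $-\mu/\sigma$ along $H$, and greater than $C_1\mu z_1\ge C_1\sigma$ along the circle. The sum of the two second fundamental forms is positive definite, so Lemma~\ref{lem:glue} attaches $T_\varphi$.

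By \eqref{eq:type}, the resulting manifold is $\NN(F,\varphi)$. It has positive Ricci curvature. Its boundary is the equator, which is totally geodesic and has positive Ricci curvature. A small conformal change makes it strictly convex.

The parameters were chosen in the following order: $\mu$; the first hole; $\kappa$ and the replacement along $\Sigma$; $t_1$, $\rho_0$, $\lambda$, $\Phi_H$ and $m$; $\eta$ and $\tau$; $C$, $C_2$ and $z_1$. Each choice depends only on earlier ones. This proves Theorem~\ref{thm:handle}. \qed

\begin{proof}[Proof of Theorem A]
Proposition~\ref{prop:pair} and Theorem~\ref{thm:handle} give an admissible metric on $\NN^5$. If $\NN^n$ is admissible, then $(\NN^n,\mathrm{id})$ is an admissible pair, so $\NN^{n+1}$ is admissible. This proves the first assertion.

Apply Lemma~\ref{lem:neck} to the constant path at the boundary metric $h$ of $\NN^n$. We obtain a collar $dt^2+a(t)^2h$ with $a''<0$, $0<a'<\mu_0$ and $\Ric_h>(n-2)\mu_0^2h$. Extend $a$ to a half-line, with $a''<0$ and with $a'$ tending to a positive limit. The Ricci blocks on the extension are
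\[
-(n-1)\frac{a''}a,\qquad \frac{\Ric_h-(n-2)a'^2}{a^2}-\frac{a''}a ,
\]
and both are positive. The metric is complete, and its underlying manifold is the interior of $\NN^n$. Since $a$ grows linearly, it has Euclidean volume growth.
\end{proof}

\section*{Verification}
No computation in this paper has been machine-checked. Apart from standard differential topology and elliptic theory, the proofs use three published results: Perelman's gluing lemma, Kronheimer's existence and uniqueness theorems, and Hamilton's theorem on three-manifolds of positive Ricci curvature.

\begin{thebibliography}{BWW}

\bibitem[BH]{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022).

\bibitem[BWW]{BWW} B. Botvinnik, M. Walsh and D. Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. \textbf{23} (2019).

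\bibitem[CC]{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

\bibitem[CDN]{CDN} Z. Chen, S. Deng and J. Ni, \emph{Positive sectional curvature on all smooth homotopy 13-spheres}, arXiv:2611.10535.

\bibitem[CN]{CN} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci curvature bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[Eh]{Eh} P. Ehrlich, \emph{Metric deformations of curvature. I}, Geom. Dedicata \textbf{5} (1976).

\bibitem[GM]{GM} D. Gromoll and W. Meyer, \emph{On complete open manifolds of positive curvature}, Ann. of Math. \textbf{90} (1969).

\bibitem[Ha]{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

\bibitem[HLY]{HLY} Y.-H. He, Z. Liu and S.-T. Yau, \emph{Positive sectional curvature on all smooth 7-spheres}, arXiv:2609.29426.

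\bibitem[K1]{K1} P. B. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem[K2]{K2} P. B. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. \textbf{29} (1989), 685--697.

\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Stud. 61, Princeton Univ. Press, 1968.

\bibitem[Na]{Na} P. Nabonnand, \emph{Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris \textbf{291} (1980).

\bibitem[Pe]{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997.

\bibitem[Re]{Re} P. Reiser, \emph{Positive Ricci curvature on twisted suspensions}, arXiv:2401.06587.

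\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982.

\bibitem[ShY]{ShY} J.-P. Sha and D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Sw]{Sw} P. Sweeney Jr., \emph{Topology of tame contractible $n$-manifolds, $n=6,7$, with positive biRicci curvature and Ricci lower bounds}, arXiv:2610.08686.

\end{thebibliography}

\end{document}
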